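\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{lmodern}
\usepackage{xcolor,microtype,mathtools,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue!55!black,
  citecolor=blue!55!black,urlcolor=blue!55!black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ima}{\operatorname{Im}}
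\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{\Large\bf Growth of the weak type $(1,1)$ constants for discrete and
continuous maximal functions over cubes and $\ell^q$ balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent\textbf{Abstract}.
Consider the centered Hardy--Littlewood maximal operator over the unit ball of
$\ell^q$, acting on $\Z^d$ or on $\R^d$.  We prove that its weak type $(1,1)$
constant tends to infinity with $d$ for every $2<q\leq\infty$.  Thus the
question of Stein and Str\"omberg has a negative answer for all these bodies.
For cubes the constant is at least $c\sqrt d$, which doubles the exponent in
the bound $cd^{1/4}$ of Iakovlev and Str\"omberg.  For fixed finite $q>2$ it is
at least $c_q\log d/\sqrt{\log\log d}$.  The latter estimate is quantitative
as $q\to2$, and gives bodies with divergent constants whose Banach--Mazur
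distance to the Euclidean ball tends to one.  The first proof rests on a random
one-dimensional lattice whose averages have the same entropy at all radii in an
interval.  The second rests on a real zero of the Fourier transform of
$\e^{-\abs s^q}$.

\section{Introduction}\label{sint}

For Euclidean balls, the Hardy--Littlewood maximal operator is now known to
have dimension-free bounds for every $p>1$, on the lattice as well as in the
continuous setting.  In the continuous setting the same holds for every
$\ell^q$ ball.  At the endpoint $p=1$ much less is understood.  Among the
$\ell^q$ balls, the cube has been the only one for which the weak type constant
is known to grow with the dimension.  We show that it grows for every $q>2$,
and that for the cube it grows much faster than previous examples indicate.

\subsection{Main results}\label{smain}

For $d\in\N$ and $1\leq q\leq\infty$, let
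\[
 B_q(d):=\{x\in\R^d:\norm x_q\leq1\},
\]
so that $B_\infty(d)=[-1,1]^d$.  Given a symmetric convex body
$G\subset\R^d$ and $t>0$, the discrete and continuous averages are
\[
 M_t^Gf(x):=\frac1{\#(tG\cap\Z^d)}\sum_{y\in tG\cap\Z^d}f(x-y),
 \qquad
 \A_t^Gf(x):=\frac1{\abs{tG}}\int_{tG}f(x-y)\dd y.
\]
We write $M_*^Gf:=\sup_{t>0}M_t^G\abs f$ and
$\A_*^Gf:=\sup_{t>0}\A_t^G\abs f$.  Let $W_\Z(G)$ and $W_\R(G)$ be the least
constants in the inequalities
\[
 \lambda\,\#\{M_*^Gf>\lambda\}\leq W_\Z(G)\norm f_{\ell^1(\Z^d)},
 \qquad
 \lambda\,\abs{\{\A_*^Gf>\lambda\}}\leq W_\R(G)\norm f_{L^1(\R^d)},
\]
required for all $f$ and all $\lambda>0$.  Our lower bounds hold for both
constants, so we put
\[
 w(G):=\min\{W_\Z(G),W_\R(G)\},\qquad w_q(d):=w(B_q(d)).
\]
Stein and Str\"omberg~\cite{SS83} asked whether the weak type constant can be
taken independent of the dimension.  Our first result concerns this question
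for cubes.

\begin{theorem}\label{cthm}
There is an absolute constant $c>0$ such that, for every $d\in\N$,
\begin{equation}\label{e01}
 w_\infty(d)\geq c\sqrt d.
\end{equation}
Moreover, for every $2\leq q<\infty$,
\begin{equation}\label{e02}
 w_q(d)\geq c\,\min\Big\{d,\frac q{\log q}\Big\}^{1/2}.
\end{equation}
\end{theorem}

For fixed $q$, the right side of \eqref{e02} remains bounded.  A different
construction gives divergence for each $q>2$.  Set
\begin{equation}\label{e03}
 \Lambda_q:=\log\Big(2+\frac1{q-2}\Big)\geq\log2,\qquad 2<q<\infty.
\end{equation}

\begin{theorem}\label{qthm}
There is an absolute constant $c>0$ such that, for every $2<q<\infty$ and every
$d\in\N$,
\begin{equation}\label{e04}
 w_q(d)\geq\frac{c\,X}{\sqrt{\log(2+X)}},\qquad\text{where }
 X:=\frac{\log d}{\Lambda_q}.
\end{equation}
In particular, $w_q(d)\geq c_q\log d/\sqrt{\log\log d}$ for $d\geq3$.
\end{theorem}

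Since $B_2(d)\subset B_q(d)\subset d^{1/2-1/q}B_2(d)$ for $q\geq2$, the choice
$q=2+(\log d)^{-2}$ gives the following consequence.

\begin{corollary}\label{near}
For $d\geq3$ there are convex bodies $G_d\subset\R^d$, invariant under
permutations and sign changes of the coordinates, such that
\[
 B_2(d)\subset G_d\subset\Big(1+\frac1{\log d}\Big)B_2(d),
 \qquad
 w(G_d)\geq\frac{c\log d}{(\log\log d)^{3/2}}.
\]
\end{corollary}

For the Euclidean ball itself, Wang, Yu, Zhang, Zhang, and
Zhao~\cite[Theorem C]{WYZZZ26} proved $W_\R(B_2(d))=O(\log\log d)$.
Corollary~\ref{near} shows that this estimate does not survive a perturbation
of the norm by a factor $1+o(1)$.

\begin{remark}
Our results are lower bounds only, and we do not determine the order of growth
of $w_q(d)$ for any $q$.  The range $1\leq q\leq2$ is not decided here.  In
particular, we do not settle whether the discrete Euclidean ball theorem of
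\cite{HNW26,JS26,Mao26} has a dimension-free endpoint.  Theorem~\ref{qthm}
shows that such an endpoint estimate cannot extend to any $q>2$.
\end{remark}

We recall the background, starting with $p>1$.  Stein~\cite{Ste82} found the
dimension-free $L^p(\R^d)$ estimate for Euclidean balls.  It was extended to
$B_q(d)$ with $q<\infty$ by M\"uller~\cite{Mul90}, and to cubes by
Bourgain~\cite{Bou14}.  The study of the lattice problem was begun by Bourgain,
Mirek, Stein, and Wr\'obel~\cite{BMS19}, who treated cubes for $p>3/2$; see
also \cite{MSW26}.  Stein's question for discrete Euclidean balls was recently
answered, for all $p>1$, by Hormozi, Niksi\'nski, and Wr\'obel~\cite{HNW26},
Jin and Su~\cite{JS26}, and Mao~\cite{Mao26}.  For other discrete $\ell^q$
balls, see Niksi\'nski~\cite{N26} and the references there.  Kosz, Mirek,
Plewa, and Wr\'obel~\cite{KMP23} showed that continuous constants never exceed
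their discrete counterparts, and that the two weak type constants of the cube
coincide.

At $p=1$, Stein and Str\"omberg~\cite{SS83} proved $W_\R(G)=O(d\log d)$ for
every $G$, and $O(d)$ for the Euclidean ball.  The second bound was lowered to
$O(\sqrt d\log d)$ by Spector and Stockdale~\cite{SS26}, and then to
$O(\log\log d)$ in \cite{WYZZZ26}.  In the opposite direction,
Aldaz~\cite{Ald11} proved that $W_\R(B_\infty(d))\to\infty$.
Aubrun~\cite{Aub09} obtained the rate $(\log d)^{1-\varepsilon}$, and Iakovlev
and Str\"omberg~\cite{IS13} the rate $d^{1/4}$.  To our knowledge, this was the
best lower bound for cubes, and no divergent lower bound was known for any fixed
finite $q$.

\subsection{Methods and outline}\label{smeth}

As in \cite{Ald11,Aub09,IS13}, we test the maximal operator on periodic data
with a product structure.  The average at a given radius is then a product of
independent random variables.  Those three papers use the counting measure on
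$\Z^d$.  The new point here is the choice of the data.  The probabilistic tools
are standard: Cram\'er's change of measure, the Berry--Esseen theorem, and the
second moment method.

The following heuristic explains Theorem~\ref{cthm}.  Let $F_L$ be the average
of a periodic measure of mean one over a cube of side $L$.  With respect to the
probability measure $F_L\dd x$ on a period cell, $\log F_L$ is approximately
normal.  Its standard deviation is of order $\sqrt d$, and its mean is the
entropy of $F_L$.  If $\log\lambda$ is within $O(\sqrt d)$ of this entropy, the
set $\{F_L\geq\lambda\}$ has density of order $1/(\lambda\sqrt d)$.  These sets
become essentially disjoint once $L$ changes by a large multiple of $1/d$.  For
$\Z^d$ the entropy has a nondegenerate maximum as a function of $L$, so one
level $\lambda$ serves only an interval of sides of length $d^{-1/4}$.  This
leads to $d^{3/4}/\sqrt d=d^{1/4}$.

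We use a different period in each coordinate.  Coordinates whose period exceeds
$L$ lose entropy as $L$ increases, while those with a slightly smaller period
gain it.  If the periods are drawn from the distribution \eqref{e10}, the two
effects cancel exactly for $1\leq L\leq4/\e$.  A single level then serves a
number of sides of order $d$, and we obtain $d/\sqrt d$.

For Theorem~\ref{qthm} we first pass from the ball to the product kernel
$\exp(-\norm y_q^q)$.  It is classical that $\e^{-\abs s^q}$ is not positive
definite when $q>2$, so its Fourier transform has a real zero.  A character in
$m-1$ variables can therefore be annihilated at $m-1$ prescribed radii, while
keeping an amplitude $\exp(-O(m\Lambda_q))$ at one further radius.  A Riesz
product of many such characters has averages at $m$ radii that are exactly
independent and identically distributed.  Dimension $d$ leaves room for $m$ of
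order $\log d/\Lambda_q$.  This construction is unavailable for $q\leq2$, where
the Fourier transform is positive.

Section~\ref{spre} contains the reduction to periodic functions and the
one-dimensional estimates.  Theorem~\ref{cthm} is proved in
Section~\ref{scub}, and Theorem~\ref{qthm} in Section~\ref{sfin}.

\subsection{Notation}\label{snot}

The letters $c$ and $C$ denote positive absolute constants, which may change
from line to line.  We write $Y\lesssim Z$ for $Y\leq CZ$.  These constants
never depend on $d$ or $q$.  We put $u_+:=\max\{u,0\}$ and $0\log0:=0$.

A function on $\R^d$ is called \emph{admissible} if it is continuous,
nonnegative, periodic in each variable, and has mean value one over a period
cell $\Omega=\prod_i[0,p_i)$.  The periods $p_i>0$ are arbitrary.  For a
measurable set $E$ with the same periods, we write
$\dens E:=\abs{E\cap\Omega}/\abs\Omega$.

\section{Preliminary Lemmas}\label{spre}

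\subsection{Periodic functions and product kernels}\label{sper}

The first lemma is a routine transference statement; compare
\cite{Ald11,KMP23}.  We include the proof because it treats both settings at
once.

\begin{lemma}\label{tran}
Let $G\subset\R^d$ be a symmetric convex body and let $f$ be admissible.  Then
\begin{equation}\label{e05}
 w(G)\geq\lambda\dens\{\A_*^Gf>\lambda\},\qquad\lambda>0.
\end{equation}
In particular, $w(G)\geq1$.
\end{lemma}

\begin{proof}
Each $\A_t^Gf$ is continuous, so $E:=\{\A_*^Gf>\lambda\}$ is open.  Let $H$ be
a finite union of closed cubes contained in $E$ and in the interior of
$\Omega$.  By compactness, there are a finite set $T\subset(0,\infty)$ and
$\eta>0$ such that
\[
 \max_{t\in T}\A_t^Gf\geq\lambda+\eta\quad\text{on }H.
\]
Choose $r$ with $tG\subset[-r,r]^d$ for all $t\in T$.  For large $R$, let $H_R$
be the union of those translates of $H$ by periods that lie in $[-R,R]^d$, and
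let $f_R:=f\one_{[-R-r,R+r]^d}$.  We have $\A_t^Gf_R=\A_t^Gf$ on $H_R$ for
$t\in T$, whence
\begin{equation}\label{e06}
 \lambda\abs{H_R}\leq W_\R(G)\int f_R.
\end{equation}

Next put $g_N(x):=f_R(x/N)$ for $x\in\Z^d$.  If $x/N\in H_R$ and $t\in T$, then
$M_{Nt}^Gg_N(x)$ is the mean of $f(x/N-y)$ over $y\in tG\cap N^{-1}\Z^d$.  The
function $f$ is bounded and uniformly continuous, and $\partial G$ has measure
zero.  Hence this mean differs from $\A_t^Gf(x/N)$ by $o(1)$ as $N\to\infty$,
uniformly in $x$.  For large $N$ we obtain
\[
 \lambda\,\#(NH_R\cap\Z^d)\leq W_\Z(G)\sum_{x\in\Z^d}g_N(x).
\]
Dividing by $N^d$ and letting $N\to\infty$ gives \eqref{e06} with $W_\Z(G)$ in
place of $W_\R(G)$.

Now divide both inequalities by $(2R)^d$ and let $R\to\infty$.  This yields
$\lambda\abs H/\abs\Omega\leq w(G)$, and \eqref{e05} follows by taking the
supremum over $H$.  For the last assertion, take $f=1$ and let
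$\lambda\uparrow1$.
\end{proof}

For $2\leq q<\infty$ and $t>0$, define the probability densities
\[
 k_q(s):=\frac{\e^{-\abs s^q}}{2\Gamma(1+1/q)}\quad(s\in\R),
 \qquad
 K_{q,t}(y):=\prod_{i=1}^d\frac1t\,k_q\Big(\frac{y_i}t\Big)\quad(y\in\R^d).
\]
Since $\e^{-1}\leq\Gamma(1+1/q)\leq1$ and $\abs s^q\geq s^2-1$, we have
\begin{equation}\label{e07}
 \tfrac12\,\e^{-\abs s^q}\leq k_q(s)\leq4\,\e^{-s^2}.
\end{equation}
The kernel $K_{q,t}$ is a decreasing function of $\norm y_q$.  By the layer
cake formula, it is an average of the normalized indicators of the balls
$rB_q(d)$, $r>0$.  Consequently, for every admissible $f$,
\begin{equation}\label{e08}
 \sup_{t>0}K_{q,t}*f\leq\A_*^{B_q(d)}f.
\end{equation}

\subsection{Sums of bounded random variables}\label{ssum}

\begin{lemma}\label{bess}
Let $Y_1,\dots,Y_n$ be independent and identically distributed, with
$\abs{Y_i-\E Y_i}\leq b$.  Put $S:=Y_1+\dots+Y_n$, and assume that
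$\sigma^2:=\Var S>0$.  Then, for every bounded interval $I$,
\begin{equation}\label{e09a}
 \Pb(S\in I)\leq\frac{\abs I+6b}\sigma.
\end{equation}
Moreover, if $60b\leq\ell\leq\sigma$, then
\begin{equation}\label{e09b}
 \Pb(\E S\leq S\leq\E S+\ell)\geq\frac\ell{10\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
By the Berry--Esseen theorem~\cite[Section XVI.5, Theorem 1]{Fel71}, the
distribution function of $(S-\E S)/\sigma$ differs from the standard normal one
by at most
\[
 3n\,\sigma^{-3}\,\E\abs{Y_1-\E Y_1}^3\leq3b/\sigma.
\]
Probabilities of intervals therefore differ by at most $6b/\sigma$.  The
standard normal density is at most $1$ everywhere and at least $1/5$ on
$[0,1]$.  Both estimates follow.
\end{proof}

\subsection{A random lattice with constant entropy}\label{slat}

Define a measure on $[1,4/\e]$ by
\begin{equation}\label{e10}
 \nu:=\frac1{\log4}\Big(\delta_1+\one_{[1,4/\e]}(p)\,\frac{\dd p}p\Big).
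\end{equation}
Its total mass is $(1+\log(4/\e))/\log4=1$.  Let $P$ have law $\nu$, and let
$\Theta$ be uniform on $[0,1)$ and independent of $P$.  For $1\leq L\leq4/\e$,
set
\begin{equation}\label{e11}
 N_L:=\#\{k\in\Z:\abs{kP-\Theta P}\leq L/2\},\qquad U_L:=\frac PL\,N_L.
\end{equation}
Thus $U_L$ is the average of the measure $P\sum_k\delta_{kP}$ over a random
interval of length $L$.  Given $P$, the variable $N_L$ almost surely equals
$\lfloor L/P\rfloor$ or $\lceil L/P\rceil$, and its mean is $L/P$.  Since
$L/P\leq4/\e<2$, it follows that
\begin{equation}\label{e12}
 N_L\in\{0,1,2\},\qquad \E(U_L\mid P)=1,\qquad
 \Pb(N_L=2\mid P)=\Big(\frac LP-1\Big)_+.
\end{equation}
If $N_L=1$, then $\e/4\leq U_L\leq4/\e$.  If $N_L=2$, then $P\leq L$ and
$\e/2\leq U_L\leq2$.  Hence
\begin{equation}\label{e13}
 \e/4\leq U_L\leq2\quad\text{whenever }U_L>0.
\end{equation}
For $L,L'\in[1,4/\e]$ we put
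\[
 \rho(L,L'):=\E\sqrt{U_LU_{L'}},\qquad
 \dd\Qb_{L,L'}:=\frac{\sqrt{U_LU_{L'}}}{\rho(L,L')}\dd\Pb.
\]
Note that $0<\rho(L,L')\leq1$ and $\dd\Qb_{L,L}=U_L\dd\Pb$.

\begin{proposition}\label{ent}
The following statements hold for all $L,L'\in[1,4/\e]$.
\begin{enumerate}
\item[\rm(i)] $\E(U_L\log U_L)=h$, where $h:=\int\log p\dd\nu(p)$ does not
depend on $L$.
\item[\rm(ii)] $\rho(L,L')\leq\exp(-c\abs{L-L'})$.
\item[\rm(iii)] Under $\Qb_{L,L'}$, we have $\abs{\log U_L}\leq1$ almost
surely, and $c\leq\Var(\log U_L)\leq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{e12},
\[
 \E(U_L\log U_L\mid P)
 =\log\frac PL+\frac PL\,\E(N_L\log N_L\mid P)
 =\log\frac PL+(\log4)\Big(1-\frac PL\Big)_+.
\]
On the other hand, the definition \eqref{e10} gives
\[
 (\log4)\int\Big(1-\frac pL\Big)_+\dd\nu(p)
 =1-\frac1L+\int_1^L\Big(\frac1p-\frac1L\Big)\dd p=\log L.
\]
Integrating the first identity against $\nu$, we see that the two terms
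$\log L$ cancel.  This proves (i).

For (ii), assume that $L<L'$.  Since $N_L\leq N_{L'}$, it follows from
\eqref{e12} that the event $\{P=1,\ N_L=1,\ N_{L'}=2\}$ has probability
$(L'-L)/\log4$.  On this event, $U_L=1/L\leq1$ and $U_{L'}=2/L'\geq\e/2$.
Therefore
\[
 1-\rho(L,L')=\frac12\,\E\big(\sqrt{U_{L'}}-\sqrt{U_L}\big)^2
 \geq\frac{(\sqrt{\e/2}-1)^2}{2\log4}\,(L'-L),
\]
which implies (ii).

The two upper bounds in (iii) follow from \eqref{e13}.  For the lower bound,
fix $a\in\R$ and let
\[
 D_a:=\big\{p\in[1,4/\e]:\abs{\log(p/L)-a}>\tfrac1{20}\ \text{and}\
 \abs{\log(2p/L)-a}>\tfrac1{20}\big\}.
\]
The excluded values of $\log p$ form a set of Lebesgue measure at most $1/5$.
Using only the continuous part of $\nu$, we get
\[
 \nu(D_a)\geq\frac{\log(4/\e)-1/5}{\log4}>\frac18.
\]
Given $P$, the event $\{N_1\geq1\}$ has probability $1/P\geq\e/4$.  On this
event both $U_L$ and $U_{L'}$ are at least $\e/4$.  If in addition $P\in D_a$,
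then $\abs{\log U_L-a}>1/20$.  Since $\rho(L,L')\leq1$, we conclude that
\[
 \Qb_{L,L'}\big(\abs{\log U_L-a}>\tfrac1{20}\big)
 \geq\frac18\Big(\frac\e4\Big)^2.
\]
Taking $a$ to be the mean of $\log U_L$ under $\Qb_{L,L'}$ completes the proof.
\end{proof}

\subsection{The Fourier transform of $k_q$}\label{sfou}

Let
\[
 \varphi_q(z):=\int_\R k_q(s)\cos(sz)\dd s,\qquad z\in\C.
\]
By \eqref{e07}, this is an entire function, and
\begin{equation}\label{e14}
 \abs{\varphi_q(\xi)}\leq1,\qquad \varphi_q(i\xi)\geq1\quad(\xi\in\R),
 \qquad \log\abs{\varphi_q(z)}\leq C(1+\abs z^2)\quad(z\in\C).
\end{equation}
We need a bound for the location of a real zero, uniform in $q$.  Recall
$\Lambda_q$ from \eqref{e03}.

\begin{lemma}\label{zero}
For every $2<q<\infty$, there is $\zeta>0$ such that $\varphi_q(\zeta)=0$ and
$\zeta^2\lesssim\Lambda_q$.
\end{lemma}

\begin{proof}
Since $\varphi_q(0)=1$, it is enough to find a negative value of $\varphi_q$ in
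an interval $[0,C\sqrt{\Lambda_q}]$.

First let $q=2+\varepsilon$, where $0<\varepsilon\leq\varepsilon_0$ and
$\varepsilon_0\leq1/2$ is a small absolute constant.  Fix a smooth even
function $\chi\geq0$, not identically zero and supported in
$\{1\leq\abs\xi\leq2\}$.  Put $\omega(y):=\int_\R\chi(\xi)\cos(y\xi)\dd\xi$.
Then $\omega$ is a Schwartz function, and
\[
 \int\omega(y)\dd y=\int y^2\omega(y)\dd y=0,\qquad
 \int\omega(y)\cos(y\eta)\dd y=2\pi\chi(\eta).
\]
For $R\geq1$ and $2\leq r\leq5/2$, define
\begin{equation}\label{e15}
 J(r):=\int_\R\e^{-\abs{y/R}^r}\omega(y)\dd y
 =2\Gamma(1+1/r)\,R\int_\R\chi(\xi)\varphi_r(R\xi)\dd\xi.
\end{equation}
Since $\varphi_2(\xi)=\e^{-\xi^2/4}$, we have $J(2)\lesssim R\e^{-R^2/4}$.
Write $\e^{-\abs y^r}=1-\abs y^r+g_r(y)$ and
$\beta(r):=\int\abs y^r\omega(y)\dd y$.  Then $\beta(2)=0$, and
\[
 \abs{\partial_rg_r(y)}
 =\abs y^r\,\big\lvert\log\abs y\big\rvert\,(1-\e^{-\abs y^r})
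 \leq\abs y^{2r}\,\big\lvert\log\abs y\big\rvert
 \lesssim\abs y^3+\abs y^6.
\]
It follows that
\begin{equation}\label{e16}
 J(q)=J(2)-R^{-q}\beta(q)+O(\varepsilon R^{-3}).
\end{equation}
To estimate $\beta(q)$, we use the scaling identity
\[
 \int_0^\infty\Big(\cos(y\eta)-1+\frac{y^2\eta^2}2\Big)
 \frac{\dd\eta}{\eta^{1+q}}=\kappa\,\abs y^q.
\]
The integrand is nonnegative, and it is at most
$\eta^{-1-q}\min\{\eta^4,\eta^2\}$ when $y=1$.  Hence
$0<\kappa\lesssim1/\varepsilon$.  Integration against $\omega(y)\dd y$ gives
\[
 \kappa\,\beta(q)=2\pi\int_0^\infty\chi(\eta)\,\eta^{-1-q}\dd\eta\geq c,
\]
so $\beta(q)\geq c\varepsilon$.  Now take $R:=4\sqrt{\log(1/\varepsilon)}$.
By \eqref{e16},
\[
 J(q)\leq CR\varepsilon^4-c\varepsilon R^{-5/2}+C\varepsilon R^{-3}<0,
\]
provided $\varepsilon_0$ is small enough.  By \eqref{e15}, $\varphi_q$ is
negative somewhere in $[R,2R]$, and $R^2\leq16\Lambda_q$.

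It remains to treat $q\geq2+\varepsilon_0$.  For every finite $q>2$, the
function $\varphi_q$ takes a negative value.  Indeed, $k_q''$ is integrable, so
$\varphi_q$ is integrable, and Fourier inversion gives
\[
 \frac{k_q(0)-k_q(s)}{s^2}
 =\frac1{2\pi}\int_\R\varphi_q(\xi)\,\frac{1-\cos(s\xi)}{s^2}\dd\xi.
\]
The left side tends to zero with $s$.  If $\varphi_q$ were nonnegative, Fatou's
lemma would give $\int\xi^2\varphi_q(\xi)\dd\xi=0$, which is impossible.  Put
$k_\infty:=\frac12\one_{[-1,1]}$.  Its transform
$\varphi_\infty(\xi)=\xi^{-1}\sin\xi$ also takes negative values.  By
\eqref{e07} and dominated convergence, $q\mapsto k_q$ is continuous from the
compact set $[2+\varepsilon_0,\infty]$ to $L^1(\R)$.  A point where $\varphi_q$
is negative therefore serves a whole neighborhood of $q$, and finitely many
points serve all $q\geq2+\varepsilon_0$.  Since $\Lambda_q\geq\log2$, the lemma
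follows.
\end{proof}

The next lemma selects the radii.  A random choice makes it unnecessary to know
the order of the zero, or the position of the other zeros.

\begin{lemma}\label{radi}
There is an absolute constant $C_1\geq1$ with the following property.  Let
$2<q<\infty$, let $\zeta$ be given by Lemma~\ref{zero}, and let $m\geq2$ be an
integer.  Then there are $t_1,\dots,t_m\in[1,\e]$ such that
\begin{equation}\label{e17}
 \prod_{l\neq j}\big\lvert\varphi_q(\zeta t_j/t_l)\big\rvert
 \geq\exp(-4C_1m\Lambda_q),\qquad1\leq j\leq m.
\end{equation}
\end{lemma}

\begin{proof}
The function $v:=\log\abs{\varphi_q}$ is subharmonic on $\C$.  For $R>0$,
consider the half-disc $\{z:\abs z<2R,\ \Ima z>0\}$ and its harmonic measure at
the point $iR$.  By scaling, this measure has density at least $c/R$ on
$[-R,R]$.  The three properties in \eqref{e14} and the sub-mean value
inequality give
\[
 0\leq v(iR)\leq C(1+R^2)-\frac cR\int_{-R}^R\abs{v(\xi)}\dd\xi.
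\]
Taking $R=\e\zeta$ and using Lemma~\ref{zero}, we obtain
\begin{equation}\label{e18}
 \int_{-1}^1\abs{v(\zeta\e^s)}\dd s
 \leq\frac\e\zeta\int_0^{\e\zeta}\abs{v(\xi)}\dd\xi
 \leq C(1+\zeta^2)\leq C_1\Lambda_q.
\end{equation}

Let $s_1,\dots,s_{2m}$ be independent and uniform on $[0,1]$.  For $j\neq l$,
the difference $s_j-s_l$ has density at most one on $[-1,1]$.  By \eqref{e18},
some realization satisfies
\[
 \sum_{j=1}^{2m}\sum_{l\neq j}\abs{v(\zeta\e^{s_j-s_l})}
 \leq4m^2C_1\Lambda_q.
\]
For at least $m$ indices $j$, the inner sum is then at most $4mC_1\Lambda_q$.
Keep $m$ such indices, relabel them, and put $t_j:=\e^{s_j}$.  Discarding the
other indices can only decrease the inner sums, so \eqref{e17} holds.
\end{proof}

\section{Proof of Theorem~\ref{cthm}}\label{scub}

\subsection{The periodic example for cubes}\label{sexa}

\begin{proposition}\label{cube}
For every $n\in\N$, there are an admissible function $f$ on $\R^n$ and a number
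$\lambda_0>0$ such that
\begin{equation}\label{e19}
 \lambda_0\dens\{\A_*^{B_\infty(n)}f>\lambda_0\}\geq c\sqrt n.
\end{equation}
\end{proposition}

\begin{proof}
For bounded $n$ we may take $f=1$ and $\lambda_0=1/2$.  We therefore assume
that $n$ exceeds a large absolute constant.

Let $(P_i,\Theta_i)$, $1\leq i\leq n$, be independent copies of $(P,\Theta)$,
and let $U_L^{(i)}$ be the corresponding variables \eqref{e11}.  For
$1\leq j\leq n$, define
\[
 L_j:=1+\frac j{3n}\in[1,4/\e],\qquad F_j:=\prod_{i=1}^nU_{L_j}^{(i)}.
\]
With $h$ as in Proposition~\ref{ent}, put
\[
 \lambda:=\e^{nh},\qquad E_j:=\{\lambda\leq F_j\leq\e^{120}\lambda\}.
\]
For $1\leq j,k\leq n$, let $\Qb^{jk}$ be the $n$-fold product of
$\Qb_{L_j,L_k}$, so that
\[
 \dd\Qb^{jk}=\rho(L_j,L_k)^{-n}\sqrt{F_jF_k}\dd\Pb.
\]
Under $\Qb^{jk}$, the variable $\log F_j$ is a sum of $n$ independent and
identically distributed terms.  By Proposition~\ref{ent}(iii),
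Lemma~\ref{bess} applies to this sum with $b=2$ and
$c\sqrt n\leq\sigma\leq\sqrt n$.

We first bound $\Pb(E_j)$ from below.  By Proposition~\ref{ent}(i), the mean of
$\log F_j$ under $\Qb^{jj}$ is $nh=\log\lambda$ for every $j$.  Since $n$ is
large, \eqref{e09b} with $\ell=120$ gives $\Qb^{jj}(E_j)\gtrsim n^{-1/2}$.
Hence
\begin{equation}\label{e20}
 \Pb(E_j)=\int_{E_j}\frac1{F_j}\dd\Qb^{jj}\gtrsim\frac1{\lambda\sqrt n}.
\end{equation}

We next bound the intersections.  On $E_j\cap E_k$ we have
$\sqrt{F_jF_k}\geq\lambda$.  By \eqref{e09a} and Proposition~\ref{ent}(ii),
\begin{equation}\label{e21}
 \Pb(E_j\cap E_k)\leq\frac1\lambda\int_{E_j}\sqrt{F_jF_k}\dd\Pb
 =\frac{\rho(L_j,L_k)^n}\lambda\,\Qb^{jk}(E_j)
 \lesssim\frac{\e^{-c\abs{j-k}}}{\lambda\sqrt n}.
\end{equation}
This includes the case $j=k$.

Let $Z:=\sum_{j=1}^n\one_{E_j}$.  Estimates \eqref{e20} and \eqref{e21} give
$\E Z\gtrsim\sqrt n/\lambda$ and $\E Z^2\lesssim\sqrt n/\lambda$.  By the
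Cauchy--Schwarz inequality,
\begin{equation}\label{e22}
 \Pb\Big(\max_{j}F_j\geq\lambda\Big)\geq\Pb(Z>0)
 \geq\frac{(\E Z)^2}{\E Z^2}\gtrsim\frac{\sqrt n}\lambda.
\end{equation}

By Fubini's theorem, we can fix values $P_i=p_i$ for which the lower bound in
\eqref{e22} holds with respect to $\Theta_1,\dots,\Theta_n$ alone.  Consider
the periodic measure
\[
 \tau:=\bigotimes_{i=1}^n\Big(p_i\sum_{k\in\Z}\delta_{kp_i}\Big),
\]
which has mean density one.  The point $x:=(\Theta_1p_1,\dots,\Theta_np_n)$ is
uniformly distributed in a period cell, and
\[
 F_j=L_j^{-n}\,\tau\big(x+[-L_j/2,L_j/2]^n\big).
\]
Let $\eta:=1/(4n)$, and let $\psi$ be a continuous probability density
supported in $[-\eta,\eta]^n$.  Then $f:=\tau*\psi$ is admissible.  Its
integral over $x+[-L_j/2-\eta,L_j/2+\eta]^n$ is at least $L_j^nF_j$, so
\[
 \A_*^{B_\infty(n)}f(x)\geq(1+2\eta)^{-n}\max_jF_j\geq\e^{-1/2}\max_jF_j.
\]
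Since $\e^{-1/2}>1/2$, estimate \eqref{e22} gives \eqref{e19} with
$\lambda_0:=\lambda/2$.
\end{proof}

\subsection{Completion of the proof}\label{scom}

\begin{proof}[Proof of Theorem~\ref{cthm}]
Estimate \eqref{e01} follows from Proposition~\ref{cube} with $n=d$ and
Lemma~\ref{tran}.

To prove \eqref{e02}, let $2\leq q<\infty$ and put
\[
 n:=\min\Big\{d,\Big\lfloor\frac q{\log(\e q)}\Big\rfloor\Big\}\geq1,
 \qquad a:=q^{-1/q}.
\]
The lower bound in \eqref{e07} gives
\[
 k_q\geq(\e q)^{-1/q}\,\frac{\one_{[-a,a]}}{2a},
\]
and $(\e q)^{-n/q}\geq\e^{-1}$ by the choice of $n$.  Take $f$ from
Proposition~\ref{cube}, and set $\widetilde f(x',x''):=f(x')$ for
$(x',x'')\in\R^n\times\R^{d-n}$.  This function is admissible on $\R^d$.  By
\eqref{e08}, for every $t>0$,
\[
 \A_*^{B_q(d)}\widetilde f(x',x'')\geq K_{q,t}*\widetilde f(x',x'')
 \geq\e^{-1}\A_{at}^{B_\infty(n)}f(x').
\]
Take the supremum over $t$, and apply Lemma~\ref{tran} at the level
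$\lambda_0/\e$.  Together with \eqref{e19}, this gives
$w_q(d)\gtrsim\sqrt n$, and \eqref{e02} follows.
\end{proof}

\section{Proof of Theorem~\ref{qthm}}\label{sfin}

\subsection{A Riesz product with independent averages}\label{srie}

\begin{proposition}\label{ries}
Let $2<q<\infty$, let $m\geq2$ and $n\geq1$ be integers, and assume that
$d\geq m(m-1)n$.  Put $\mu:=\exp(-4C_1m\Lambda_q)$.  Then there are an
admissible function $f$ on $\R^d$ and radii $t_1,\dots,t_m$ such that
\begin{equation}\label{e23}
 K_{q,t_j}*f(x)=\prod_{r=1}^n\big(1+\mu\cos\theta_{j,r}(x)\big),
 \qquad1\leq j\leq m.
\end{equation}
Here the $mn$ angles $\theta_{j,r}(x)$ are independent and uniformly
distributed modulo $2\pi$ when $x$ is uniform in a period cell.
\end{proposition}

\begin{proof}
Take $\zeta$ and $t_1,\dots,t_m$ from Lemmas~\ref{zero} and~\ref{radi}.  Label
$m(m-1)n$ of the coordinates of $x$ as $x_{j,r,l}$, where $1\leq j,l\leq m$,
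$l\neq j$, and $1\leq r\leq n$.  Define
\[
 \theta_{j,r}(x):=\sum_{l\neq j}\frac{\zeta}{t_l}\,x_{j,r,l},\qquad
 \Phi_j(t):=\prod_{l\neq j}\varphi_q(\zeta t/t_l),\qquad
 a_j:=\frac\mu{\Phi_j(t_j)}.
\]
By \eqref{e17}, the number $a_j$ is well defined and lies in $[-1,1]$.  Set
\[
 f(x):=\prod_{j=1}^m\prod_{r=1}^n\big(1+a_j\cos\theta_{j,r}(x)\big).
\]
This function is nonnegative, has period $2\pi t_l/\zeta$ in $x_{j,r,l}$, and
is constant in the unlabelled coordinates.  Distinct angles involve disjoint
sets of coordinates.  They are therefore independent and uniform on a period
cell, and $f$ has mean one.

The kernel $K_{q,t}$ is a product of even functions of the coordinates.  The
convolution thus acts on each factor separately, and
\[
 K_{q,t}*f=\prod_{j=1}^m\prod_{r=1}^n
 \big(1+a_j\Phi_j(t)\cos\theta_{j,r}\big).
\]
If $i\neq j$, then $\Phi_j(t_i)$ contains the factor $\varphi_q(\zeta)=0$.  On
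the other hand, $a_j\Phi_j(t_j)=\mu$.  This proves \eqref{e23}.
\end{proof}

\subsection{Completion of the proof}\label{send}

\begin{proof}[Proof of Theorem~\ref{qthm}]
Recall that $X=\log d/\Lambda_q$, and put $m:=\lfloor X/(16C_1)\rfloor$.  Since
$w_q(d)\geq1$, we may assume that $m$ exceeds a large absolute constant.
Define
\[
 \mu:=\exp(-4C_1m\Lambda_q),\qquad n:=\lceil6\mu^{-2}\log m\rceil.
\]
Our choice of $m$ and the bound $C_1\Lambda_q\geq\log2$ give
$2^{8m}\leq\mu^{-2}\leq\sqrt d$.  In particular,
\begin{equation}\label{e24}
 \mu\leq\frac1{240},\qquad6\log m\leq n\mu^2\leq7\log m,
\end{equation}
and
\[
 m(m-1)n\leq7m^3\mu^{-2}\leq\mu^{-4}\leq d.
\]
Hence Proposition~\ref{ries} applies.  With respect to the uniform probability
measure $\Pb$ on a period cell, the functions $F_j:=K_{q,t_j}*f$,
$1\leq j\leq m$, are independent and identically distributed, with mean one.

We estimate the upper tail of $F_1$.  Under $\dd\Qb:=F_1\dd\Pb$, the variable
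$S:=\log F_1$ is a sum of $n$ independent copies of
\[
 Y:=\log(1+\mu\cos\theta),
\]
where $\theta$ has density $(1+\mu\cos\theta)/(2\pi)$ on $[0,2\pi)$.  Clearly
$\abs Y\leq2\mu$.  The inequality $(1+u)\log(1+u)\geq u+u^2/3$, valid for
$\abs u\leq1/2$, gives $\E Y\geq\mu^2/6$.  If $Y'$ is an independent copy of
$Y$ with angle $\theta'$, then
$\abs{Y-Y'}\geq\frac\mu2\abs{\cos\theta-\cos\theta'}$.  The density of each
angle is at least half the uniform density, so
\[
 \frac{\mu^2}{32}\leq\frac12\,\E(Y-Y')^2=\Var Y\leq4\mu^2.
\]
Let $\lambda:=\exp(\E_\Qb S)$ and $\sigma^2:=\Var_\Qb S$.  Since $m$ is large,
\eqref{e24} yields
\[
 \lambda\geq m,\qquad1\leq\sigma\lesssim\sqrt{\log m}.
\]
We may apply \eqref{e09b} with $b=4\mu$ and $\ell=1$.  It follows that
\[
 p:=\Pb(F_1\geq\lambda)
 \geq\frac1{\e\lambda}\,\Qb(\lambda\leq F_1\leq\e\lambda)
 \gtrsim\frac1{\lambda\sqrt{\log m}}.
\]
Markov's inequality gives $p\leq1/\lambda\leq1/m$.  By independence,
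\[
 \Pb\Big(\max_jF_j\geq\lambda\Big)=1-(1-p)^m\geq\frac{mp}2
 \gtrsim\frac m{\lambda\sqrt{\log m}}.
\]
Finally, $\A_*^{B_q(d)}f\geq\max_jF_j$ by \eqref{e08}.  Applying
Lemma~\ref{tran} at the level $\lambda/2$, we obtain
$w_q(d)\gtrsim m/\sqrt{\log m}$, which is \eqref{e04}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{near}]
Take $G_d:=B_q(d)$ with $q:=2+(\log d)^{-2}$.  Then
\[
 d^{1/2-1/q}\leq\exp\Big(\frac1{4\log d}\Big)\leq1+\frac1{\log d},
 \qquad\Lambda_q\lesssim\log\log d.
\]
The first inequality gives the inclusions.  The second, together with
Theorem~\ref{qthm}, gives the lower bound for $w(G_d)$.
\end{proof}

\end{document}
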